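\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\z}{\mathbf{z}}
\newcommand{\w}{\mathbf{w}}
\newcommand{\xv}{\mathbf{x}}
\newcommand{\yv}{\mathbf{y}}
\newcommand{\ev}{\mathbf{e}}
\newcommand{\mv}{\mathbf{m}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\lv}{\boldsymbol\ell}
\newcommand{\btheta}{\boldsymbol\theta}
\newcommand{\balpha}{\boldsymbol\alpha}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\DeclareMathOperator{\im}{Im}
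\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\Pic}{Pic}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Real-rooted exponential sums and secular determinants]{Every real-rooted exponential polynomial divides a secular determinant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A secular determinant is a function $\det(I-Ue^{ixL})$ with $U$ unitary and $L$ positive diagonal. Its zeros are the eigenvalues of a quantum graph. We prove that every real-rooted exponential polynomial divides one: the Lee-Yang polynomial in the theorem of Alon, Cohen and Vinzant can be chosen, in the same number of variables, to be a factor of a unitary determinantal polynomial. Hence every $\N$-valued Fourier quasicrystal on the line lies in the spectrum of a quantum graph. The cofactor is unnecessary when the frequencies have rank at most two, and we show that it is needed in every higher rank. We also deduce that every hyperbolic polynomial, singular or not, has a multiple with a definite determinantal representation.
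\end{abstract}

\maketitle

\section{Introduction}

A \emph{secular determinant} is a function $\det(I-Ue^{ixL})$ of $x\in\C$, where $U$ is a unitary matrix and $L$ is a diagonal matrix with positive diagonal entries. It has only real zeros. A standard way to see this is to introduce several variables. Given block sizes $N_1,\dots,N_n\ge1$, put
\[
Z(\z)=z_1I_{N_1}\oplus\dots\oplus z_nI_{N_n}.
\]
If all $|z_j|<1$ then $UZ(\z)$ has norm less than one, and if all $|z_j|>1$ then its inverse does. So $\det(I-UZ(\z))$ vanishes in neither of these two regions. A polynomial with this property is called a \emph{Lee-Yang polynomial}. Its restriction to $\z=\exp(ix\lv)$ is real-rooted for all $\lv\in\R_+^n$.

Consider an exponential polynomial $f(x)=\sum_{j=0}^sc_je^{\lambda_jx}$, with $s\geq1$, nonzero $c_j$ and distinct $\lambda_j\in\C$, where $\lambda_0$ has the least imaginary part. The \emph{rank} of $f$ is the dimension of the $\Q$-span of the numbers $\im(\lambda_j-\lambda_0)$. Alon, Cohen and Vinzant \cite[Theorem~1.1]{ACV} proved that if $f$ is real-rooted of rank $n$, then $f(x)=e^{\lambda_0x}p(\exp(ix\lv))$ for a Lee-Yang polynomial $p$ in $n$ variables and a vector $\lv\in\R_+^n$ with $\Q$-linearly independent entries. Our main result is that the Lee-Yang property of $p$ can always be certified by a unitary matrix.

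\begin{thm}\label{thm:main}
Let $f$ be a real-rooted exponential polynomial of rank $n$. Then there are a vector $\lv\in\R_+^n$ with $\Q$-linearly independent entries, block sizes $N_1,\dots,N_n$, a unitary matrix $U$, and coprime Lee-Yang polynomials $p,q\in\C[z_1,\dots,z_n]$ such that
\[
f(x)=e^{\lambda_0x}p(\exp(ix\lv))\qquad\text{and}\qquad p(\z)\,q(\z)=\det(I-UZ(\z)).
\]
They can be chosen so that, with $L=Z(\lv)$, the following also hold.
\begin{enumerate}
\item The function $q(\exp(ix\lv))$ does not vanish at any simple zero of $f$.
\item There is a unitary matrix $U'$ such that the zeros of $f$ are exactly the common zeros of $\det(I-Ue^{ixL})$ and $\det(I-U'e^{ixL})$.
\end{enumerate}
\end{thm}

The proof is given in Section~\ref{sec:proof}. One would like to dispense with the cofactor $q$. The next theorem, proved in Section~\ref{sec:cofactor}, determines the ranks in which this is possible. Its first part follows at once from known results in two variables. The other two parts allow matrices $U$ and $L$ of any size, with no condition on the positive entries of $L$.

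\begin{thm}\label{thm:sharp}\leavevmode
\begin{enumerate}
\item If $n\le2$, then $q$ can be taken constant in Theorem~\ref{thm:main}.
\item There is a real-rooted $f$ of rank $3$, with only simple zeros, such that $ce^{\lambda x}f(x)$ is not a secular determinant for any $c,\lambda\in\C$.
\item For each $n\ge4$ there is a real-rooted $f$ of rank $n$, with a double zero at $0$, with the following property. If $k\geq1$, $g$ is an exponential polynomial and $f^kg$ is a secular determinant, then $g(0)=0$.
\end{enumerate}
\end{thm}

\begin{remark}
By part (3), the word ``simple'' cannot be deleted from Theorem~\ref{thm:main}, and in rank at least four the cofactor cannot be replaced by a power of $f$. We do not know whether a power always suffices in rank three. Our proof gives no explicit bound on the size of $U$.
\end{remark}

\begin{example}\label{ex:OU}
The function $f(x)=\sin(\pi x)+\varepsilon\sin x$ of \cite{OU}, also studied in \cite{ACV}, has rank two. For real $\varepsilon$ with $0<|\varepsilon|<1$, take $\lv=(\pi-1,\pi+1)$, $N_1=N_2=1$ and
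\[
U=\begin{pmatrix}-\varepsilon&\sqrt{1-\varepsilon^2}\\ \sqrt{1-\varepsilon^2}&\varepsilon\end{pmatrix}.
\]
Then $\det(I-UZ(\z))=1+\varepsilon z_1-\varepsilon z_2-z_1z_2$, and $f(x)=\frac i2e^{-i\pi x}\det(I-Ue^{ixL})$. Example~\ref{ex:OUcont} shows how this matrix arises.
\end{example}

Theorem~\ref{thm:main} is motivated by \emph{$\N$-valued Fourier quasicrystals}. These are the nonzero measures $\mu=\sum_{x\in\Lambda}a_x\delta_x$ on $\R$, with $\Lambda$ locally finite and $a_x\in\N$, such that $\mu$ is tempered, $\hat\mu$ is a measure with locally finite support, and $|\hat\mu|$ is tempered. By the work of Kurasov and Sarnak \cite{KS}, Olevskii and Ulanovskii \cite{OU}, and \cite{ACV}, they are exactly the zero counting measures of real-rooted exponential polynomials. The description by Lee-Yang polynomials has since been extended to $\R^d$, with Lee-Yang varieties in their place, by Alon, Kummer, Kurasov and Vinzant \cite{AKKV}, Wei \cite{Wei}, and Alon and Kummer \cite{AK}.

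The construction of Kurasov and Sarnak grew out of the spectral theory of graphs. By a \emph{quantum graph} we mean here the self-adjoint operator $-i\,d/dt$ on $\bigoplus_jL^2[0,L_{jj}]$, with the condition that the vector of initial values is $U$ times the vector of terminal values. Its eigenvalues, with multiplicity, are the zeros of $\det(I-Ue^{ixL})$. Our theorems say how far the general quasicrystal is from being such a spectrum.

\begin{cor}\label{cor:FQ}
A measure $\mu$ on $\R$ is an $\N$-valued Fourier quasicrystal if and only if it counts the zeros of an exponential polynomial that divides a secular determinant. In that case $\mu$ is bounded above by the eigenvalue counting measure of a quantum graph, and the support of $\mu$ is the intersection of the spectra of two quantum graphs with the same edge lengths. There are $\N$-valued Fourier quasicrystals with unit masses that are not the spectrum of any quantum graph.
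\end{cor}

Two earlier results on determinantal multiples are closest to ours. Grinshpan, Kaliuzhnyi-Verbovetskyi, Vinnikov and Woerdeman \cite{GKVW2} showed that a polynomial with no zeros in the \emph{closed} polydisc divides $\det(I-KZ(\z))$ for a strict contraction $K$. Kummer \cite{Kummer} showed that a hyperbolic polynomial with \emph{no real singularities} has a definite determinantal multiple. Both use a Positivstellensatz, as we do, and their hypotheses supply the strict positivity that it requires. Our polynomials vanish on the torus and may be singular there. The new step, Proposition~\ref{prop:local}, recovers strict positivity on a resolution of singularities. It also removes the hypothesis from Kummer's theorem. Recall that a real form $h$ is \emph{hyperbolic} with respect to $\ev\in\R^n$ if $h(\ev)\ne0$ and $t\mapsto h(\yv+t\ev)$ is real-rooted for every $\yv\in\R^n$.

\begin{cor}\label{cor:hyp}
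Every form that is hyperbolic with respect to $\ev$ divides $\det(\sum_jy_jA_j)$ for some Hermitian matrices $A_j$ with $\sum_je_jA_j$ positive definite.
\end{cor}

We prove this in Section~\ref{sec:hyp}. The generalized Lax conjecture asks in addition that the multiple have the same hyperbolicity cone. Kummer and Netzer \cite{KN} prove the conjecture for strictly hyperbolic polynomials, and the preprint \cite{OpenAI} gives a counterexample in general.

\medskip
{\bf Notation.} We write $\D$ for the open unit disc, $\T$ for the unit circle, $\R_+=(0,\infty)$ and $\one=(1,\dots,1)$. The exponential of a vector is taken entrywise, and $\z^{\balpha}=\prod_jz_j^{\alpha_j}$. We put $Y=(\PP^1)^n$ and let $\sigma$ be the involution $z_j\mapsto1/\overline{z_j}$ of $Y$, whose fixed set is $\T^n$. For a polynomial $p$, the closure in $Y$ of its zero set in $(\C^*)^n$ is denoted by $V(p)$.

\section{Blow-ups and a reduction}\label{sec:local}

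We first strengthen the Lee-Yang property by a monomial substitution. We then show that, on a resolution of the zero set, the functions $1-z_j\overline{z_j'}$ satisfy local linear relations with positive coefficients. Here and in Section~\ref{sec:kernels} we assume $n\ge2$.

\begin{Def}
A nonconstant Lee-Yang polynomial $p$ is \textbf{closed} if every point of $V(p)\setminus\T^n$ has a coordinate of modulus less than one and a coordinate of modulus greater than one (possibly $\infty$).
\end{Def}

This is the sign condition in the definition of a strict Lee-Yang variety in \cite{AKKV}, without the requirement of smoothness. It passes to nonconstant factors.

\begin{lem}\label{lem:closed}
Let $p_0$ be a nonconstant Lee-Yang polynomial, and let $A$ be an invertible $n\times n$ matrix with positive integer entries and rows $\balpha_1,\dots,\balpha_n$. Then $p(\w)=p_0(\w^{\balpha_1},\dots,\w^{\balpha_n})$ is a closed Lee-Yang polynomial. Given $\lv_0\in\R_+^n$, one can choose $A$ so that $A^{-1}\lv_0\in\R_+^n$.
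\end{lem}

\begin{proof}
Clearly $p$ is Lee-Yang and nonconstant. Suppose that $\w\in Y\setminus\T^n$ has all $|w_j|\le1$. As the entries of $A$ are positive, every monomial $\w^{\balpha_i}$ has modulus less than one near $\w$. Hence $\w\notin V(p)$. The case that all $|w_j|\ge1$ is the same.

Let $J$ be the all-ones matrix. The invertible matrix $\diag(\lv_0)(I+J)$ has positive entries and maps $\one$ to $(n+1)\lv_0$. Approximate it by a rational matrix and clear denominators.
\end{proof}

\begin{lem}\label{lem:real}
If $p$ is an irreducible closed Lee-Yang polynomial, then $V(p)\cap\T^n$ is Zariski dense in $V(p)$. In particular $V(p)$ is invariant under $\sigma$.
\end{lem}

\begin{proof}
For $a$ in a dense subset of $\T^n$, the polynomial $s\mapsto p(sa)$ is nonconstant, and its roots lie in $\T$. So $\C^*\cdot(V(p)\cap\T^n)$ is Zariski dense in $(\C^*)^n$. The Zariski closure of $V(p)\cap\T^n$ therefore has dimension at least $n-1$.
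\end{proof}

Until the end of Section~\ref{sec:kernels}, fix an irreducible closed Lee-Yang polynomial $p$ and put $V=V(p)$. The Cayley transform turns $\sigma$ into complex conjugation, so $V\subset Y$ is defined over $\R$. We use Hironaka's theorem \cite[Main Theorem I*]{Hironaka} over $\R$, in the following form. There is a sequence
\[
Y_r\to\dots\to Y_1\to Y_0=Y,
\]
with strict transforms $V_k\subset Y_k$ of $V$, such that $V_r$ is smooth and $Y_{k+1}$ is the blow-up of $Y_k$ along a smooth center $C_k$. The center is defined over $\R$, it lies in the singular locus of $V_k$, and the multiplicity of $V_k$ is locally constant along it. (For a hypersurface, the last condition is normal flatness.) Put $X=V_r$ and let $\pi:X\to V$ be the projection. It is an isomorphism over the smooth points of $V$.

The involution $\sigma$ lifts to each $Y_k$. We call its fixed points \emph{real}, and we call a holomorphic function $u$ \emph{real} if $u\circ\sigma=\overline u$.

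\begin{Def}
Let $a\in V_k$ be a real point. Real coordinates $(t,\xv)=(t,x_1,\dots,x_{n-1})$ on $Y_k$, centered at $a$, are \textbf{hyperbolic} if $t$ takes a real value at every point of $V_k$ near $a$ at which $\xv\in\R^{n-1}$.
\end{Def}

The next lemma is standard.

\begin{lem}\label{lem:weier}
In hyperbolic coordinates, $V_k$ has a reduced local equation
\[
h=t^m+\gamma_1(\xv)t^{m-1}+\dots+\gamma_m(\xv),
\]
where the $\gamma_\nu$ are real, $h(\cdot,\xv)$ is real-rooted for small real $\xv$, and $m$ is the multiplicity of $V_k$ at $a$.
\end{lem}

\begin{proof}
The $t$-axis is not contained in $V_k$, so Weierstrass preparation gives such an equation with $\gamma_\nu(0)=0$. For small real $\xv$ its roots are small, hence real, and so the $\gamma_\nu$ are real. The sum of the squares of the roots is an analytic function of $\xv$. It is nonnegative for real $\xv$ and vanishes at $0$, so it is $O(|\xv|^2)$. Thus every root is $O(|\xv|)$, and $\gamma_\nu$ vanishes to order at least $\nu$.
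\end{proof}

Let $\overline X$ be the conjugate variety of $X$. For $b\in X$, let $\cR_b$ be the ring of holomorphic germs on $X\times\overline X$ at $(b,b)$. Its elements are functions of $(y,y')$ that are holomorphic in $y$ and antiholomorphic in $y'$. For a function $u$ holomorphic near $b$, or near the image of $b$ in some $Y_k$, define
\[
\Delta u=u(y)-\overline{u(y')}\in\cR_b .
\]
Then
\begin{equation}\label{eq:leibniz}
\Delta(uv)=u(y)\,\Delta v+\overline{v(y')}\,\Delta u .
\end{equation}
Also, if $\xv(b)=0$ and $\gamma$ is a convergent power series with real coefficients, then
\begin{equation}\label{eq:taylor}
\Delta\gamma(\xv)=\gamma(\xv(y))-\gamma\big(\overline{\xv(y')}\big)\in(\Delta x_1,\dots,\Delta x_{n-1}).
\end{equation}

Blow-ups were used to study the roots of hyperbolic polynomials by Kurdyka and Paunescu \cite{KP}. The conclusion of the next proposition is similar to the condition that defines the strict closure of a ring \cite{Lipman}. The point $b$ in it need not be real.

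\begin{prop}\label{prop:local}
Let $b\in X$ and $0\le k\le r$. Suppose that the image $a\in V_k$ of $b$ is real, and let $(t,\xv)$ be hyperbolic coordinates at $a$. Then $\Delta t$ belongs to the ideal $\cI=(\Delta x_1,\dots,\Delta x_{n-1})$ of $\cR_b$.
\end{prop}

\begin{proof}
We use descending induction on $k$. Take $h$ as in Lemma~\ref{lem:weier}. If $k=r$, then $m=1$, so $t=-\gamma_1(\xv)$ on $V_r$ and \eqref{eq:taylor} applies. If $k<r$ and $a\notin C_k$, then the blow-up is an isomorphism near $a$ and the induction hypothesis applies.

Suppose that $a\in C_k$. By \eqref{eq:taylor}, neither the hypothesis nor the conclusion changes if we add a real function of $\xv$ to $t$ or make a real change of the coordinates $\xv$. Since $h$ has multiplicity $m$ along $C_k$, the derivative $\partial_t^{m-1}h=m!\,(t+\gamma_1/m)$ vanishes on $C_k$. Replacing $t$ by $t+\gamma_1/m$, we may assume that $C_k\subset\{t=0\}$. The center is smooth, $\sigma$-invariant and of codimension at least two. So we may also assume that
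\[
C_k=\{t=x_1=\dots=x_d=0\},\qquad d\ge1 .
\]
Now $h\in(t,x_1,\dots,x_d)^m$, which means that $\gamma_\nu\in(x_1,\dots,x_d)^\nu$ for all $\nu$.

It follows that $V_{k+1}$ misses the point $[t:x_1:\dots:x_d]=[1:0:\dots:0]$ of the fiber over $a$. After renumbering, the image $a'\in V_{k+1}$ of $b$ therefore lies in the chart with real coordinates
\[
t'=t/x_1,\qquad x_i'=x_i/x_1\ \ (2\le i\le d),\qquad x_i'=x_i\ \ (i=1\text{ or }i>d).
\]
In this chart $V_{k+1}$ is defined by
\[
h'=(t')^m+\sum_{\nu=1}^m\frac{\gamma_\nu}{x_1^\nu}\,(t')^{m-\nu},
\]
whose coefficients are holomorphic in $\xv'$. For real $\xv'$ with $x_1\neq0$, the roots of $h'$ are those of $h$ divided by $x_1$, so they are real. By continuity they are also real for real $\xv'$ with $x_1=0$.

We claim that $\Delta t'\in(\Delta x_1',\dots,\Delta x_{n-1}')$. If some $x_i'(a')$ is not real, then $\Delta x_i'$ is a unit of $\cR_b$ and the claim is trivial. Otherwise $t'(a')$ is real as well, so $a'$ is a real point. After a translation by real constants, $(t',\xv')$ are then hyperbolic coordinates at $a'$, and the claim is the induction hypothesis.

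By \eqref{eq:leibniz}, $x_1(y)\Delta x_i'=\Delta x_i-\overline{x_i'(y')}\Delta x_1$ for $2\le i\le d$. Hence $x_1(y)\Delta x_i'\in\cI$ for every $i$, and the claim gives $x_1(y)\Delta t'\in\cI$. Therefore
\[
\Delta t=x_1(y)\,\Delta t'+\overline{t'(y')}\,\Delta x_1\in\cI.\qedhere
\]
\end{proof}

Let $\cH_j$ be the pullback to $X$ of $\cO(1)$ from the $j$-th factor of $Y$. Write $z_j\circ\pi=u_j/v_j$, where the sections $u_j,v_j$ of $\cH_j$ are the homogeneous coordinates. Define
\[
\delta_j(y,y')=v_j(y)\overline{v_j(y')}-u_j(y)\overline{u_j(y')} .
\]
A local trivialization of $\cH_j$ makes $\delta_j$ an element of $\cR_b$. Changing the trivialization multiplies it by a unit that is positive at $(b,b)$.

\begin{cor}\label{cor:positive}
For every $b\in X$ there are $k_1,\dots,k_n\in\cR_b$ with $\sum_jk_j\delta_j=0$ and $k_j(b,b)>0$ for all $j$.
\end{cor}

\begin{proof}
Let $a=\pi(b)$. Suppose first that $a\notin\T^n$. Since $p$ is closed, both signs occur among the real numbers $\delta_j(b,b)$. So $\sum_j\kappa_j\delta_j(b,b)=0$ for some positive constants $\kappa_j$. Choose $i$ such that $\delta_i$ is a unit, put $k_j=\kappa_j$ for $j\ne i$, and solve for $k_i$. Then $k_i(b,b)=\kappa_i$.

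Now suppose that $a\in\T^n$. Use the real coordinates $\btheta$ given by $z_j=a_je^{i\theta_j}$, and trivialize $\cH_j$ by $v_j$. Then $\delta_j=1-e^{i\Delta\theta_j}$ is $-i\Delta\theta_j$ times a unit with value $1$ at $(b,b)$. So we may replace $\delta_j$ by $\Delta\theta_j$. Let $S\subset\C^n$ be the space of values at $(b,b)$ of all relations $\sum_jk_j\Delta\theta_j=0$. It is closed under conjugation, because the functions $\overline{k_j(y',y)}$ form another relation.

Let $\ev\in\R^n$ be nonzero with nonnegative entries. Choose real linear coordinates $(t,\xv)$ in $\btheta$-space with $t(\ev)=1$ and $\xv(\ev)=0$. Where $\xv$ is real we have $|z_j|=e^{-e_j\im t}$. As $p$ is closed, such a point can lie on $V$ only if $\im t=0$. Thus the coordinates are hyperbolic, and Proposition~\ref{prop:local} gives a relation with $\sum_jk_je_j=1$. So no such $\ev$ is orthogonal to $S\cap\R^n$. By Stiemke's theorem of the alternative, $S\cap\R^n$ contains a vector with positive entries.
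\end{proof}

\section{Hermitian kernels}\label{sec:kernels}

We now assemble the local relations into a single global relation whose coefficients are sums of Hermitian squares. A \emph{Hermitian form of degree $e$} on $\C^{l+1}$ will mean a polynomial $K(\zeta,\zeta')$ that is homogeneous of degree $e$ in each of $\zeta$ and $\overline{\zeta'}$ and satisfies $\overline{K(\zeta',\zeta)}=K(\zeta,\zeta')$. An example of degree one is $\langle\zeta,\zeta'\rangle=\sum_i\zeta_i\overline{\zeta_i'}$.

\begin{thm}[Quillen \cite{Quillen}]\label{thm:quillen}
Let $K$ be a Hermitian form with $K(\zeta,\zeta)>0$ for all $\zeta\ne0$. For all large $m$ there are finitely many homogeneous polynomials $\psi_\kappa$ such that
\[
\langle\zeta,\zeta'\rangle^mK(\zeta,\zeta')=\sum_\kappa\psi_\kappa(\zeta)\overline{\psi_\kappa(\zeta')}.
\]
\end{thm}

If $K$ has degree $e$, we can take the $\psi_\kappa$ to span all homogeneous polynomials of degree $e+m$. Indeed, apply the theorem to $K-\epsilon\langle\zeta,\zeta'\rangle^e$ for small $\epsilon>0$, and expand the remaining term in monomials.

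Fix a very ample line bundle $\cM$ on $X$ such that each $\cM\otimes\cH_j^{-1}$ is generated by global sections.

\begin{prop}\label{prop:global}
For all large $d$ there are finite families $(g_{j\mu})_\mu$ spanning $H^0(X,\cM^d\otimes\cH_j^{-1})$, for $1\le j\le n$, such that
\begin{equation}\label{eq:global}
\sum_{j=1}^n\delta_j(y,y')\sum_\mu g_{j\mu}(y)\overline{g_{j\mu}(y')}=0\qquad\text{for all }y,y'\in X.
\end{equation}
\end{prop}

\begin{proof}
Embed $X$ in $\PP^l$ by $\cM$. Let $(\rho_{j\nu})_\nu$ be a basis of $H^0(X,\cM\otimes\cH_j^{-1})$, and put
\[
\eta_j(y,y')=\delta_j(y,y')\sum_\nu\rho_{j\nu}(y)\overline{\rho_{j\nu}(y')}.
\]
This is a section of the ample line bundle $\cM\boxtimes\overline\cM$ on $X\times\overline X$, and $\overline{\eta_j(y',y)}=\eta_j(y,y')$. By a \emph{relation} we mean a tuple $(K_1,\dots,K_n)$ of Hermitian forms of a common degree $e$ with $\sum_jK_j\eta_j=0$ on $X\times\overline X$. We call it \emph{positive} at a point of $\PP^l$ if all the functions $K_j(\zeta,\zeta)/|\zeta|^{2e}$ are positive there. Multiplying a relation by $\langle\zeta,\zeta'\rangle$ raises its degree without changing these functions.

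We first find a relation that is positive at a given point $b\in\PP^l$. If $b\notin X$, take every $K_j$ equal to $\psi(\zeta)\overline{\psi(\zeta')}$, where $\psi$ vanishes on $X$ but not at $b$. If $b\in X$, consider the kernel of the map
\[
(\eta_1,\dots,\eta_n):\cO^n_{X\times\overline X}\to\cM\boxtimes\overline\cM .
\]
The sums $\sum_\nu|\rho_{j\nu}(b)|^2$ are positive. So by Corollary~\ref{cor:positive}, the analytic stalk of this kernel at $(b,b)$ has an element whose value is a positive vector. The kernel is a coherent sheaf. By Serre's theorems, its twist by $(\cM\boxtimes\overline\cM)^e$ is generated by global sections for large $e$. Hence some global section has positive value at $(b,b)$. For large $e$ every section of $\cM^e$ is a polynomial in $\zeta$. By the K\"unneth formula, the components of our section are then polynomials in $\zeta$ and $\overline{\zeta'}$. Their Hermitian parts form a relation that is positive at $b$.

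By compactness there are finitely many relations $K^{(i)}$, of a common degree $e$, whose sets of positivity cover $\PP^l$. If $(\phi_i)$ is a subordinate partition of unity, then $\sum_i\phi_i(\zeta)K_j^{(i)}(\zeta,\zeta)/|\zeta|^{2e}>0$ on $\PP^l$ for all $j$. The functions $\Phi(\zeta,\zeta)/|\zeta|^{2\deg\Phi}$, with $\Phi$ a Hermitian form, make up a real algebra that contains the constants and separates the points of $\PP^l$. By the Stone--Weierstrass theorem, we can replace the $\phi_i$ by such functions, with forms $\Phi_i$ of a common degree, and keep the inequalities. Then $K=\sum_i\Phi_iK^{(i)}$ is a relation that is positive everywhere.

Apply Theorem~\ref{thm:quillen} to each $K_j$. For all large $d$ we obtain families $(\psi_{j\kappa})_\kappa$, each spanning the homogeneous polynomials of degree $d-1$, with
\[
\sum_j\eta_j(y,y')\sum_\kappa\psi_{j\kappa}(y)\overline{\psi_{j\kappa}(y')}=0.
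\]
Let the $g_{j\mu}$ be the products $\psi_{j\kappa}\rho_{j\nu}$. Then \eqref{eq:global} holds. Since the $\rho_{j\nu}$ generate $\cM\otimes\cH_j^{-1}$, Serre vanishing shows that these products span $H^0(X,\cM^d\otimes\cH_j^{-1})$ for large $d$.
\end{proof}

Fix $d\geq1$ so large that Proposition~\ref{prop:global} applies and that $\cL=\cM^d$ satisfies
\begin{equation}\label{eq:vanish}
H^i\Big(X,\cL\otimes\bigotimes_{j\in J}\cH_j^{-1}\Big)=0\qquad\text{for all }i>0\text{ and }J\subset\{1,\dots,n\}.
\end{equation}
The following lemma will control the cofactor.

\begin{lem}\label{lem:koszul}
For $a\in\T^n$, let $W_a\subset H^0(X,\cL)$ be the span of the sections $(u_j-a_jv_j)g_{j\mu}$. Then $W_a$ has codimension $0$ if $a\notin V$, and codimension $1$ if $a$ is a smooth point of $V$.
\end{lem}

\begin{proof}
The sections $u_j-a_jv_j$ cut out the scheme $\pi^{-1}(a)$, which is empty or one reduced point. Let $\cK_\bullet$ be their Koszul complex tensored with $\cL$, and let $\mathcal B_i\subset\mathcal Z_i\subset\cK_i$ be its boundaries and cycles. Call a sheaf acyclic if it has no higher cohomology. Each $\cK_i$ is acyclic by \eqref{eq:vanish}. Each $\mathcal Z_i/\mathcal B_i$ is acyclic because it is supported on $\pi^{-1}(a)$. If $\mathcal B_i$ is acyclic, then so is $\mathcal Z_i$, and hence so is $\mathcal B_{i-1}=\cK_i/\mathcal Z_i$. As $\mathcal B_n=0$, all these sheaves are acyclic.

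In particular $H^0(\cK_1)\to H^0(\mathcal B_0)$ is onto, which says that $W_a=H^0(\mathcal B_0)$. Since $\mathcal B_0$ is acyclic, $H^0(\cL)/W_a\cong H^0(\cL|_{\pi^{-1}(a)})$.
\end{proof}

\begin{example}[Example~\ref{ex:OU} continued]\label{ex:OUcont}
The curve $1+\varepsilon z_1-\varepsilon z_2-z_1z_2=0$ is smooth, and $z_2=(1+\varepsilon z_1)/(\varepsilon+z_1)$ on it. Any two of its points $\z,\z'$ satisfy
\[
(1-z_1\overline{z_1'})(1-\varepsilon^2)+(1-z_2\overline{z_2'})(\varepsilon+z_1)\overline{(\varepsilon+z_1')}=0 .
\]
This is a relation of the form \eqref{eq:global}, with $g=(\sqrt{1-\varepsilon^2},\,\varepsilon+z_1)^T$. It says that $Z(\z)g(\z)\mapsto g(\z)$ preserves inner products. The matrix of this isometry is the matrix $U$ of Example~\ref{ex:OU}.
\end{example}

\section{Proof of the main theorem}\label{sec:proof}

We pass from \eqref{eq:global} to a unitary matrix by the ``lurking isometry'' argument, which is used for Lee-Yang polynomials in two variables in \cite{GIK,GKVW}.

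\begin{prop}\label{prop:LY}
Let $p$ be a closed Lee-Yang polynomial in $n\ge2$ variables. There are block sizes $N_1,\dots,N_n$, unitary matrices $U_\tau$ and polynomials $q_\tau$, indexed by $\tau\in\T$, such that
\[
p(\z)\,q_\tau(\z)=\det(I-U_\tau Z(\z)).
\]
If $a\in\T^n$ is not a singular point of any irreducible component of $V(p)$, then $q_\tau(a)\neq0$ for all but finitely many $\tau$.
\end{prop}

\begin{proof}
By taking direct sums and permuting coordinates, we may assume that $p$ is irreducible. We use the notation of the last two sections. Let $N_j$ be the number of sections $g_{j\mu}$, let $N=\sum_jN_j$, and let $W=H^0(X,\cL)$. Define linear maps $F,G:W^*\to\C^N$ by
\[
F\phi=\big(\phi(v_jg_{j\mu})\big)_{j,\mu},\qquad G\phi=\big(\phi(u_jg_{j\mu})\big)_{j,\mu}.
\]
Equation \eqref{eq:global} is an identity in $W\otimes\overline W$. Applying $\phi\otimes\overline\phi$ to it gives $\|F\phi\|=\|G\phi\|$. So $G\phi\mapsto F\phi$ is a well-defined isometry from $\ran G$ onto $\ran F$. Let $U_0$ be its extension by zero on $(\ran G)^\perp$. Let $U_1$ vanish on $\ran G$ and map $(\ran G)^\perp$ isometrically onto $(\ran F)^\perp$. Then $U_\tau=U_0+\tau U_1$ is unitary for $\tau\in\T$.

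Let $\z\in V\cap(\C^*)^n$, and let $\phi$ be evaluation at a point of $\pi^{-1}(\z)$, in some trivialization of $\cL$. Then $G\phi=Z(\z)F\phi$. Also $F\phi\ne0$, since $\cL\otimes\cH_j^{-1}$ is generated by global sections. Thus $F\phi$ is a nonzero vector in the kernel of $I-U_\tau Z(\z)$. Hence $p$ divides $\det(I-U_\tau Z(\z))$, and we let $q_\tau$ be the quotient.

Now let $a$ be as in the statement. Put $D=Z(a)$, which is unitary, and $E_\tau=\ker(I-U_\tau D)$. For $\xi\in E_\tau$ and $\xi'\in E_{\tau'}$ we have
\begin{align*}
\langle\xi,\xi'\rangle&=\langle U_0D\xi,U_0D\xi'\rangle+\tau\overline{\tau'}\,\langle U_1D\xi,U_1D\xi'\rangle,\\
\langle\xi,\xi'\rangle=\langle D\xi,D\xi'\rangle&=\langle U_0D\xi,U_0D\xi'\rangle+\langle U_1D\xi,U_1D\xi'\rangle .
\end{align*}
So the subspaces $U_1DE_\tau$ of $\C^N$ are pairwise orthogonal, and at most $N$ of them are nonzero.

Take $\tau$ with $U_1DE_\tau=0$, and let $\xi\in E_\tau$. Then $D\xi=G\phi$ for some $\phi\in W^*$, and $\xi=U_\tau G\phi=F\phi$. The equation $G\phi=DF\phi$ says that $\phi$ vanishes on $W_a$. By Lemma~\ref{lem:koszul}, $E_\tau=0$ if $a\notin V$, and $\dim E_\tau\le1$ if $a\in V$. Since $U_\tau D$ is unitary, $\dim E_\tau$ is the order of vanishing at $s=1$ of
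\[
\det(I-sU_\tau D)=p(sa)\,q_\tau(sa).
\]
In both cases the first factor accounts for this order, so $q_\tau(a)\ne0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By \cite[Theorem~1.1]{ACV}, $f(x)=e^{\lambda_0x}p_0(\exp(ix\lv_0))$, where $p_0$ is a Lee-Yang polynomial in $n$ variables and $\lv_0\in\R_+^n$ has $\Q$-linearly independent entries. If $n=1$, then the roots of $p_0$ lie in $\T$, so $p_0(z)=p_0(0)\det(I-zU)$ for a diagonal unitary matrix $U$. We take $p=p_0$, $q$ constant and $U'=U$.

Let $n\ge2$. Take $A$ and $p$ from Lemma~\ref{lem:closed}, with $\lv=A^{-1}\lv_0\in\R_+^n$. The entries of $\lv$ are $\Q$-linearly independent, and $f(x)=e^{\lambda_0x}p(\exp(ix\lv))$. Take $U_\tau$ and $q_\tau$ from Proposition~\ref{prop:LY}. Each $q_\tau$ is Lee-Yang, because it divides a Lee-Yang polynomial.

By Lemma~\ref{lem:real}, each component of $V(p)$ contains a point of $\T^n$ at which $V(p)$ is smooth. Choose one such point on each component. To these add the points $\exp(ix\lv)$ with $x$ a simple zero of $f$, which are also smooth points of $V(p)$. This is a countable set, so for some $\tau$ the polynomial $q=q_\tau$ vanishes at none of its points. Then $q$ is coprime to $p$, and (1) holds with $U=U_\tau$.

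The zeros of $\det(I-Ue^{ixL})$ are real and form a countable set. If $x$ is one of them and $f(x)\ne0$, then $\exp(ix\lv)\in\T^n\setminus V(p)$. Choose $\tau'$ such that $q_{\tau'}$ vanishes at none of these points. Then (2) holds with $U'=U_{\tau'}$.
\end{proof}

\section{Hyperbolic polynomials}\label{sec:hyp}

Near any of its zeros, a unitary determinant can be replaced by a Hermitian one.

\begin{lem}\label{lem:germ}
Let $U$ be unitary, and let $D(\btheta)$ be a real diagonal matrix depending linearly on $\btheta\in\R^n$. Let the columns of $E_0$ be an orthonormal basis of $\ker(I-U)$. Near $\btheta=0$,
\[
\det(I-Ue^{iD(\btheta)})=\omega(\btheta)\det M(\btheta),
\]
where $\omega$ and $M$ are real analytic, $\omega(0)\ne0$, and $M(\btheta)=E_0^*D(\btheta)E_0+O(|\btheta|^2)$ is Hermitian.
\end{lem}

\begin{proof}
Let $B=Ue^{iD(\btheta)}$, and let $\Pi(\btheta)$ be the spectral projection of $B$ for the eigenvalues near $1$. It is orthogonal and analytic in $\btheta$. The columns of $E=\Pi E_0(E_0^*\Pi E_0)^{-1/2}$ are an orthonormal basis of its range. So $E^*BE=e^{iM}$, where $M$ is analytic and Hermitian and $M(0)=0$. Using $UE_0=E_0$, $E_0^*U=E_0^*$ and $E^*E=I$, we find that the linear term of $E^*BE$ is $iE_0^*D(\btheta)E_0$. Finally,
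\[
\det(I-B)=\det(I-e^{iM})\det(I-B(I-\Pi)).
\]
The second factor does not vanish at $0$, and the first is $\det M$ times an analytic function that does not vanish at $0$.
\end{proof}

With $D(x)=xL$, and $Ue^{ix_0L}$ in place of $U$, the lemma shows that the order of a zero $x_0$ of a secular determinant is its multiplicity as an eigenvalue, as stated in the introduction.

\begin{proof}[Proof of Corollary~\ref{cor:hyp}]
Let $h$ have degree $m\geq1$ in $n$ variables. The case $n=1$ is trivial, so let $n\geq 2$. By G\aa rding \cite{Garding}, $\ev$ lies in an open convex cone $C$ such that $h(\yv)\ne0$ whenever $\im\yv\in C\cup-C$. Choose coordinates in which $\ev=\one$ and $\R_+^n\subset C$. Then
\[
p_0(\z)=\prod_j(1+z_j)^m\cdot h\Big(i\frac{1-z_1}{1+z_1},\dots,i\frac{1-z_n}{1+z_n}\Big)
\]
is a Lee-Yang polynomial. Apply Lemma~\ref{lem:closed} with $A=I+J$ to get a closed Lee-Yang polynomial $p$. Since $i(1-e^{i\theta})/(1+e^{i\theta})=\tan(\theta/2)$, the lowest homogeneous term of $p(\exp(i\btheta))$ at $0$ is a nonzero multiple of $h(A\btheta)$.

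By Proposition~\ref{prop:LY}, $p$ divides some $\det(I-UZ(\z))$. By Lemma~\ref{lem:germ}, the lowest term of $\det(I-Ue^{iZ(\btheta)})$ is a nonzero multiple of $\det(E_0^*Z(\btheta)E_0)$. This form is nonzero because $E_0^*Z(\one)E_0=I$. Lowest terms multiply, so $h(\yv)$ divides $\det(E_0^*Z(A^{-1}\yv)E_0)$. At $\yv=\one$ the matrix is $I/(n+1)$.
\end{proof}

\section{The cofactor}\label{sec:cofactor}

We now prove Theorem~\ref{thm:sharp}.

\begin{proof}[Proof of Theorem~\ref{thm:sharp}(1)]
The case $n=1$ was treated in Section~\ref{sec:proof}. For $n=2$ we use \cite[Proposition~3.1 and Theorem~3.2]{GKVW}; see also \cite{GIK}. These results say that a nonconstant $p\in\C[z_1,z_2]$ with $p(0)=1$ equals $\det(I-UZ(\z))$ for a unitary $U$, provided that it has no zeros in $\D^2$ and that $s\mapsto p(sa)$ has all its roots in $\T$ for each $a\in\T^2$. This applies to $p_0/p_0(0)$, with $p_0$ the Lee-Yang polynomial from \cite{ACV}.
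\end{proof}

The counterexamples need two lemmas. The first, which is classical, supplies real-rooted functions. The second eliminates edge lengths outside the rational span of $\lv$.

\begin{lem}\label{lem:cos}
Let $\beta(x)$ be a finite linear combination of functions $e^{i\omega x}$ with $-T<\omega<T$, and suppose that $-1\le\beta\le1$ on $\R$. Then $\cos(Tx)-\beta(x)$ is real-rooted. If $\sup_\R|\beta|<1$, it has infinitely many zeros and they are simple.
\end{lem}

\begin{proof}
The inequality of Duffin and Schaeffer \cite[\S6.2]{Boas} gives $|\beta(x)|\le\sup_\R|\beta|\cdot\cosh(T\im x)$ for $x\in\C$. If $\sup_\R|\beta|<1$, it follows that $|\beta(x)|<|\cos(Tx)|$ on the vertical lines through $\frac\pi T\Z$. The same holds for large $|\im x|$. By Rouch\'e's theorem there is exactly one zero between consecutive lines, and by symmetry it is real. The general case follows from Hurwitz's theorem.
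\end{proof}

\begin{lem}\label{lem:project}
Let $\lv\in\R_+^n$ have $\Q$-linearly independent entries, and let $F(\btheta)$ be a trigonometric polynomial with frequencies in $\Z^n$. Suppose that $F(x\lv)g(x)=\det(I-Ue^{ixL})$ is a secular determinant, for an exponential polynomial $g$. Then
\[
F(\btheta)G(\btheta)=\det(I-Ue^{iD(\btheta)}),
\]
where $D(\btheta)$ is diagonal, its entries are rational linear forms, $D(\lv)$ is positive definite, and $G$ is a trigonometric polynomial with frequencies in $\Q^n$ and $G(0)=g(0)$. If $g$ has only one term, then so does $G$.
\end{lem}

\begin{proof}
Extend $\ell_1,\dots,\ell_n$ to a basis of the $\Q$-span of these numbers and the entries of $L$. Define a $\Q$-linear map $\rho$ from this span to $\Q^n$ as follows. Send $\ell_j$ to the $j$-th unit vector, and send each new basis element $\omega$ to a rational vector whose inner product with $\lv$ is close to $\omega$. If the approximations are good enough, then $\langle\rho(L_{jj}),\lv\rangle>0$ for all $j$. Extend $\rho$ to a $\Q$-linear map on $\C$. The rule $e^{i\omega x}\mapsto e^{i\langle\rho(\omega),\btheta\rangle}$ defines a ring homomorphism on exponential polynomials that preserves the value at the origin. Apply it to the given identity.
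\end{proof}

In rank at least four the obstruction is local. It is of the sum-of-squares type studied for hyperbolic polynomials by Netzer, Plaumann and Thom \cite{NPT}. The first hyperbolic polynomials with no determinantal power were found by Br\"and\'en \cite{Branden}.

\begin{proof}[Proof of Theorem~\ref{thm:sharp}(3)]
For $\yv\in\R^{n-1}$ put
\[
R(\yv)=y_1^4y_2^2+y_1^2y_2^4+y_3^6-3y_1^2y_2^2y_3^2+\sum_{j=4}^{n-1}y_j^6 .
\]
By Motzkin \cite{Motzkin}, $R$ is nonnegative and is not a sum of squares of real cubic forms. On $[-1,1]^{n-1}$ we have $R\le n-1$. Writing $\btheta=(\yv,t)$, let
\[
F(\yv,t)=\cos t-1+\tfrac1nR(\sin y_1,\dots,\sin y_{n-1}).
\]
Choose $\lv\in\R_+^n$ with $\Q$-linearly independent entries and $\ell_n>6\max_{j<n}\ell_j$. Then $f(x)=F(x\lv)$ is real-rooted by Lemma~\ref{lem:cos}, and it has a double zero at $0$. It has rank $n$, since its frequencies include $\pm\ell_n$, $4\ell_1\pm2\ell_2$ and $6\ell_j$ for $3\le j<n$.

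Suppose that $f^kg$ is a secular determinant and $g(0)\ne0$. By Lemmas~\ref{lem:project} and~\ref{lem:germ}, near $0$ the function $F^k$ is a unit times $\det M$. Here $M$ is analytic and Hermitian, $M(0)=0$, and the linear term $M_1$ of $M$ is positive definite at $\lv$. After a constant congruence we have $M_1(\lv)=\ell_nI$. Comparing lowest terms shows that $M$ has size $2k$ and that $\det M_1=t^{2k}$. Replacing $\btheta$ by $\btheta-s\lv$, we see that every eigenvalue of $M_1(\yv,t)$ equals $t$. Hence $M_1=tI$.

Let $\mu_1\le\dots\le\mu_{2k}$ be the eigenvalues of $M$. Then $\mu_i(\yv,0)=O(|\yv|^2)$, and Weyl's inequality gives
\begin{equation}\label{eq:weyl}
\mu_i(\yv,t)=\mu_i(\yv,0)+t+O\big(|t|(|\yv|+|t|)\big).
\end{equation}
For small $\yv\neq0$, each $\mu_i(\yv,\cdot)$ therefore changes sign on $[-|\yv|,|\yv|]$. It vanishes at some $t$ in this interval, and there $F(\yv,t)=0$. This forces $t^2=\frac2nR(\yv)+O(|\yv|^7)$. By \eqref{eq:weyl}, $\mu_i(\yv,0)^2=t^2(1+O(|\yv|))$. Summing over $i$ gives
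\[
\sum_{i,j}|M_{ij}(\yv,0)|^2=\tfrac{4k}nR(\yv)+O(|\yv|^7).
\]
So each $M_{ij}(\yv,0)$ vanishes to order at least three. The real and imaginary parts of their cubic terms express $R$ as a sum of squares, which is a contradiction.
\end{proof}

In rank three we use a global obstruction. It comes from the Noether--Lefschetz theorem, which Colliot-Th\'el\`ene \cite{CT} applied in a similar spirit to sums of squares. Lemma~\ref{lem:project} introduces denominators, so we need this theorem for all the covers $\w\mapsto\w^k=(w_1^k,w_2^k,w_3^k)$ at once. The usual infinitesimal proof \cite[Chapter~6]{Voisin} adapts as follows.

Let $\mathcal P\cong\C^{27}$ be the space of Laurent polynomials $P=\sum c_{\balpha}\z^{\balpha}$ with $\balpha\in\{-1,0,1\}^3$. Let $\mathcal P_\R$ be its real form, given by $c_{-\balpha}=\overline{c_{\balpha}}$. For $k\ge1$, regard $P(\w^k)$ as a section of $\cO(2k,2k,2k)$ on $Y=(\PP^1)^3$, and let $S_k$ be its divisor.

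\begin{lem}\label{lem:NL}
For almost every $P\in\mathcal P_\R$, the following holds for all $k\geq 1$. The surface $S_k$ is smooth and irreducible. So are the six curves $D_j^0,D_j^\infty$ cut on it by $w_j=0,\infty$. The restriction $\Pic(Y)\to\Pic(S_k)$ is an isomorphism.
\end{lem}

\begin{proof}
A proper analytic subset of a ball in $\mathcal P$ meets $\mathcal P_\R$ in a null set. So it suffices to fix $k$ and show that the exceptions lie in countably many such subsets. Write $S=S_k$. Our linear system has no base points and consists of ample divisors. By Bertini's theorem, $S$ and the six curves are smooth and connected for $P$ in a nonempty Zariski open set $\Omega$.

By the Lefschetz hyperplane theorem, $H^1(S,\C)=0$, and $H^2(Y,\Z)\to H^2(S,\Z)$ is injective with torsion-free cokernel. Let $H^2_{\rm van}$ be the orthogonal complement of its image. It remains to exclude nonzero rational classes of type $(1,1)$ in $H^2_{\rm van}$.

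Cover $\Omega$ by countably many balls, and identify the cohomology groups of the surfaces over each ball. Fix a ball and a nonzero rational class $\gamma\in H^2_{\rm van}$. Let $\mathcal T\subset Y\setminus S$ be the tube over a cycle dual to $\gamma$. If $\gamma$ has type $(1,1)$, it is orthogonal to the holomorphic $2$-forms on $S$, so
\begin{equation}\label{eq:period}
\int_{\mathcal T}\frac{\w^{\mv}}{P(\w^k)}\,\frac{dw_1\,dw_2\,dw_3}{w_1w_2w_3}=0\qquad\text{for all }\mv\in\Z^3\text{ with }\max_j|m_j|<k .
\end{equation}
These are analytic equations in $P$. Suppose that they hold on the whole ball. Differentiating with respect to $c_{\balpha}$ gives
\[
\int_{\mathcal T}\frac{\w^{\mv+k\balpha}}{P(\w^k)^2}\,\frac{dw_1\,dw_2\,dw_3}{w_1w_2w_3}=0 .
\]
Every integer vector with entries of absolute value less than $2k$ has the form $\mv+k\balpha$. So these integrands span $H^0(Y,K_Y(2S))$. By the K\"unneth formula, $H^i(Y,\Omega_Y^j(lS))=0$ for $i,l>0$ and $j\geq0$. Under this hypothesis, Griffiths' theorem \cite[Theorem~6.5]{Voisin} says that the residues of the forms in $H^0(Y,K_Y(2S))$ span $H^{2,0}\oplus H^{1,1}_{\rm van}$. The real class $\gamma$ is thus orthogonal to this space and to its conjugate, hence to all of $H^2_{\rm van}$. So $\gamma=0$, a contradiction. Therefore \eqref{eq:period} defines a proper analytic subset of the ball.
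\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}(2)]
Choose $P\in\mathcal P_\R$ as in Lemma~\ref{lem:NL}, with all coefficients nonzero and $2|c_\one|>\sum_{\balpha\ne\pm\one}|c_{\balpha}|$. Choose $\lv\in\R_+^3$ with $\Q$-linearly independent entries. Then $f(x)=P(\exp(ix\lv))$ has rank three and is real on $\R$. After scaling $f$ and translating $x$, Lemma~\ref{lem:cos} applies with $T=\ell_1+\ell_2+\ell_3$. So $f$ has infinitely many zeros, all real and simple.

Suppose that $ce^{\lambda x}f(x)$ is a secular determinant. Apply Lemma~\ref{lem:project}, let $k$ be a common denominator of all the rational numbers that occur, and put $\w=\exp(i\btheta/k)$. The matrix $B(\w)=Ue^{iD(\btheta)}$ is then $U$ times a diagonal matrix of Laurent monomials, and $\det(I-B(\w))$ is a monomial times $P(\w^k)$.

Let $S^\circ=S_k\cap(\C^*)^3$. By Lemma~\ref{lem:NL}, the boundary curves generate $\Pic(S_k)$, so $\Pic(S^\circ)=0$. Also, a principal divisor supported on the boundary has the form $\sum_jm_j(D_j^0-D_j^\infty)$. So every unit on $S^\circ$ is a constant times a monomial $\w^{\mv}$, and it is constant only if $\mv=0$.

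The differential of $\det(I-B)$ vanishes nowhere on $S^\circ$, so $I-B$ has corank one there. Its kernel is a line bundle, which must be trivial. Hence there is a regular map $\xi:S^\circ\to\C^N\setminus\{0\}$ with $B\xi=\xi$. The surface $S^\circ$ is $\sigma$-invariant and $B(\sigma\w)^*=B(\w)^{-1}$. So the regular row vector $\xi^\dagger(\w)=\xi(\sigma\w)^*$ satisfies $\xi^\dagger B=\xi^\dagger$. It follows that $\adj(I-B)=\kappa\,\xi\xi^\dagger$ on $S^\circ$ for a unit $\kappa$.

Let $\partial=\sum_j\ell_j\,\partial/\partial\theta_j$. Then $\partial B=iBD(\lv)$, and Jacobi's formula gives $\partial\det(I-B)=-i\kappa\,\xi^\dagger D(\lv)\xi$ on $S^\circ$. Therefore
\[
\partial\big(P(\w^k)\big)=c'\,\w^{\mv}\,\xi^\dagger D(\lv)\xi\qquad\text{on }S^\circ
\]
for some $c'\ne0$ and $\mv\in\Z^3$. On $S^\circ\cap\T^3$ the left side is real and $\xi^\dagger D(\lv)\xi>0$. So $c'\w^{\mv}=\overline{c'}\w^{-\mv}$ there. This set is the nonempty real locus of a smooth irreducible surface, so it is Zariski dense. Thus $\w^{2\mv}$ is constant on $S^\circ$, which gives $\mv=0$, and $c'$ is real. Consequently $f'$ has the sign of $c'$ at every zero of $f$. This is impossible at two consecutive simple zeros.
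\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:FQ}]
A factor of a secular determinant is real-rooted. So the first two assertions follow from Theorem~\ref{thm:main} and the classification of \cite{KS,OU,ACV}. By Hadamard's factorization theorem, two exponential polynomials with the same zeros and multiplicities differ by a factor $ce^{\lambda x}$. The last assertion therefore follows from Theorem~\ref{thm:sharp}(2).
\end{proof}

\end{document}
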